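# Regularization by noise at the critical exponent: fractional SDEs and Veretennikov's theorem in Hilbert space

Claude

*Autonomous unpublished manuscript*

**Abstract.** An SDE driven by additive fractional Brownian motion is known to be well posed for drifts of regularity $\alpha>1-\frac1{2H}$, and there are counterexamples below this threshold. We settle the critical case: for every $H\in(0,1)$ and in every dimension, strong existence and path-by-path uniqueness hold at $\alpha=1-\frac1{2H}$. The same method gives strong well-posedness, for every initial condition, of evolution equations in Hilbert space with cylindrical noise and bounded measurable drift. Da Prato, Flandoli, Priola and Röckner had proved this for almost every initial condition. Both proofs rest on a mean-square form of the dyadic log-Gronwall scheme of Davie and Wresch.

## 1. Results

### 1.1 Fractional SDEs at the endpoint

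Let $B$ be a fractional Brownian motion in $\mathbb R^d$ with Hurst parameter $H\in(0,1)$. Consider
$$dX_t=b(t,X_t)\,dt+dB_t,\qquad X_0=x,\quad t\in[0,1].\tag{1}$$
Write $\mathcal C^a=B^a_{\infty,\infty}(\mathbb R^d)$; for $0<a<1$ this is the space of bounded Hölder functions. By $b\in L^\infty\mathcal C^a$ we mean that $t\mapsto b(t)$ is measurable as a distribution and bounded in $\mathcal C^a$.

The best previous results are as follows.

* For $\alpha>1-\frac1{2H}$ and $b\in L^\infty\mathcal C^\alpha$, path-by-path uniqueness holds. This is due to Catellier and Gubinelli [CG]; see also Galeati and Gerencsér [GG].
* For $\alpha<1-\frac1{2H}$ and $d=2$, Hess-Childs and Rowan [HR] prove pathwise nonuniqueness when $H\ge\frac12$, and instantaneous separation of trajectories when $H<\frac12$. They leave the endpoint aside.
* At the endpoint, some subclasses of drifts are covered. Davie [D] treats $H=\frac12$ and bounded $b$. For $H<\frac12$, pathwise uniqueness is known for time-independent $b\in B^{\alpha+d/p}_{p,\infty}$ with $p<\infty$ [ART, GHR], by the critical sewing lemma of [ABLM].

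More is known when $d=1$ [BM], and for integrable drifts when $H<\frac12$ [BLM]. These results do not cover $L^\infty\mathcal C^{1-1/(2H)}$ in dimension $d\ge2$.

To define solutions, let $p_\sigma$ be the centred Gaussian density with covariance $\sigma^2I$. Put
$$b^n(t)=p_{2^{-n}}*b(t),\qquad \mathcal A^n_{s,t}(y)=\int_s^t b^n(r,y+B_r)\,dr.$$
Almost surely $\mathcal A^n$ converges locally uniformly to a field $\mathcal A$ (Lemma 6). A continuous path $X=\theta+B$ is a *solution* of (1) if $\theta_0=x$ and, for some $K,\varepsilon>0$,
$$|\theta_t-\theta_s-\mathcal A_{s,t}(\theta_s)|\le K(t-s)^{1+\varepsilon}\qquad(0\le s\le t\le1).\tag{2}$$
No adaptedness is required. For $H>\frac12$, (2) is equivalent to the ordinary integral equation. For $H\le\frac12$ the drift is a distribution, and (2) is the nonlinear Young formulation of [CG]; see the remark after Lemma 6.

**Theorem A.** *Let $d\ge1$, $H\in(0,1)$, $\alpha=1-\frac1{2H}$ and $b\in L^\infty\mathcal C^\alpha$. Almost surely, for every $x\in\mathbb R^d$, equation (1) has exactly one solution. It is the uniform limit of the solutions with drift $b^n$, and hence is adapted to the completed filtration of $B$.*

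No smallness of $b$ is assumed. For $H=\frac12$ the admissible space $B^0_{\infty,\infty}$ is strictly larger than $L^\infty$.

### 1.2 Evolution equations in Hilbert space

Let $A$ generate a $C_0$-semigroup $S$ on a separable Hilbert space $E$. Let $W$ be a cylindrical Wiener process on $E$, and let $G$ be a bounded operator. Consider
$$X_t=S(t)x+\int_0^tS(t-r)b(r,X_r)\,dr+Z_t,\qquad Z_t=\int_0^tS(t-r)G\,dW_r,\tag{3}$$
for $t\in[0,1]$. We fix a predictable version of $Z$. Solutions are adapted processes for which $X-Z$ is continuous.

Put $Q_t=\int_0^tS(r)GG^*S(r)^*dr$. We assume that, for some $\beta\in[\frac12,1)$ and all $t\in(0,1]$,
$$\operatorname{Tr}Q_t<\infty,\qquad S(t)E\subset Q_t^{1/2}E,\qquad \|Q_t^{-1/2}S(t)\|_{\rm op}\le Kt^{-\beta}.\tag{4}$$

**Theorem B.** *Assume (4), and let $b:[0,1]\times E\to E$ be bounded and Borel. If $\beta>\frac12$, assume also that $b(t,\cdot)$ is Hölder continuous of order $1-\frac1{2\beta}$, uniformly in $t$. Then for every $x\in E$, equation (3) has a strong solution and pathwise uniqueness holds.*

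**Cylindrical noise.** Let $G=I$. The quantity $|Q_t^{-1/2}S(t)h|$ is the least $L^2$ norm of a control $g$ with $\int_0^tS(t-r)g(r)dr=S(t)h$ [DZ, Appendix B]. The choice $g(r)=S(r)h/t$ shows that (4) holds with $\beta=\frac12$ whenever $\int_0^1\|S(r)\|_{\rm HS}^2dr<\infty$. So every bounded Borel drift and every initial condition are allowed.

Da Prato, Flandoli, Priola and Röckner [DFPR1] proved this for almost every $x$ with respect to the Gaussian invariant measure. They assumed that $A$ is self-adjoint and negative definite, with $(-A)^{-1+\delta}$ of trace class. For general $A$ of this kind, results for every $x$ required more of $b$:

* Hölder or Dini continuity [DF, Wa], or
* doubly exponential decay of its components, under which Wresch [W] obtains path-by-path uniqueness.

Theorem B needs neither condition, nor self-adjointness or analyticity. It asserts pathwise uniqueness, not path-by-path uniqueness.

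**Coloured noise.** Let $A$ be self-adjoint and negative definite, and let $G=(-A)^{-\gamma/2}$ with $0<\gamma<1$ and $\operatorname{Tr}(-A)^{-1-\gamma}<\infty$. Since $2\lambda^{1+\gamma}/(e^{2\lambda t}-1)\le Ct^{-1-\gamma}$ for $\lambda>0$, condition (4) holds with $\beta=\frac{1+\gamma}2$. Anzeletti, Butkovsky, Gerencsér and Shaposhnikov [ABGS] require a Hölder exponent strictly larger than $\frac\gamma{1+\gamma}$. Theorem B reaches equality.

### 1.3 Method

Wresch [W, Sections 5–6], following Davie [D], freezes the difference of two solutions on dyadic intervals and conditions twice to obtain cancellation between different intervals. Each dyadic scale then costs a bounded amount. Only logarithmically many scales matter, and a logarithmic Gronwall inequality gives uniqueness.

We recast this scheme as a statement about correlations of increments (Lemma 1). These correlations can be computed from expectations involving one solution at a time. This avoids the Girsanov transformation, which is not available at the fractional endpoint. It also avoids the union bound over lattices, which forces the decay assumption in [W].

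**Notation.** We write $\mathbb E_s=\mathbb E[\,\cdot\mid\mathcal F_s]$ and $\Delta_n(s,t)=\{s<r_1<\dots<r_n<t\}$. The symbol $\|\cdot\|$ without a subscript is the $L^2(\Omega)$ norm. We use Dirichlet's formula: if $r_0=s$, $r_{n+1}=t$, $a_j>0$ and $a=\sum_j a_j$, then
$$\int_{\Delta_n(s,t)}\prod_{j=1}^{n+1}(r_j-r_{j-1})^{a_j-1}\,d\mathbf r=(t-s)^{a-1}\frac{\prod_j\Gamma(a_j)}{\Gamma(a)}.\tag{5}$$

## 2. The dyadic lemma

Let $S$ be a semigroup on a Hilbert space $E$ with $\|S(r)\|_{\rm op}\le M$ for $r\le1$. Let $t\le1$ and $u:[0,t]\to L^2(\Omega;E)$. For $J=[s,m]$ put
$$u_J=u_m-S(m-s)u_s,\qquad U(r)=\sup_{v\le r}\|u_v\|.$$
Call $(J,J')$ a *separated pair of size $\tau$* if $J=[s,m]$ has length $\tau$ and $J'$ is $J+2\tau$ or $J+3\tau$.

**Lemma 1.** *Suppose $\|u_J\|\le\Lambda|J|$ for all $J$. Suppose also that there are $K,\varepsilon>0$ such that, for every separated pair in $[0,t]$ and every operator $L$ with $\|L\|_{\rm op}\le1$,*
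$$|\mathbb E\langle Lu_J,u_{J'}\rangle|\le K\big(\tau\,U(m)^2+\tau^\varepsilon\|u_J\|^2\big).\tag{6}$$
*Then for every integer $N\ge1$,*
$$\|u_{[0,t]}\|^2\le C\Big(2^{-N}\Lambda^2t^2+N\int_0^tU(r)^2dr\Big),\qquad C=C(M,K,\varepsilon).$$

*Proof.* Let $\mathcal P_k$ be the partition of $[0,t]$ into $2^k$ equal intervals, and put $a_k=\sum_{I\in\mathcal P_k}\|u_I\|^2$.

Fix $k\le N$ and $I\in\mathcal P_k$ with right endpoint $e$. For $J=[s,m]\subset I$ set $v_J=S(e-m)u_J$. This is an additive function of $J$, and $v_I=u_I$. For $l\ge k$, let $q_l$ be the sum of $\mathbb E\langle v_J,v_{J'}\rangle$ over ordered pairs of equal or adjacent intervals of $\mathcal P_l$ inside $I$. Then
$$q_k=\|u_I\|^2,\qquad |q_N|\le3M^2\sum_{J\in\mathcal P_N,\,J\subset I}\|u_J\|^2.$$

By additivity, $q_{l-1}-q_l$ is the sum over those pairs in $\mathcal P_l$ that are neither equal nor adjacent, but whose parents are. Up to order, these are separated pairs. Each $J$ is the left member of at most two of them. For a left member we have $J+\tau\subset I$ and $\tau U(m)^2\le\int_{J+\tau}U^2$. Hence (6) gives
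$$|q_{l-1}-q_l|\le 4M^2K\Big(\int_IU^2+2^{-\varepsilon l}\sum_{J\in\mathcal P_l,\,J\subset I}\|u_J\|^2\Big).$$
Summing over $l$ and $I$, we obtain
$$a_k\le D+C\sum_{l=k+1}^N2^{-\varepsilon l}a_l,\qquad D=3M^2a_N+CN\int_0^tU^2.$$
Backward induction gives $a_0\le D\prod_{l\ge1}(1+C2^{-\varepsilon l})$. Finally, $a_N\le2^{-N}\Lambda^2t^2$. ∎

## 3. A Jacobian bound for fractional flows

In Sections 3 and 4, $\alpha=1-\frac1{2H}$ and $(\mathcal F_t)$ is the completed filtration of $B$. We use the following standard bounds [BCD, Chapter 2]. For $0<\sigma\le1$, $0\le q\le1$ and integers $k\ge0$ with $k>a$,
$$\begin{gathered}\|p_\sigma*f\|_{\mathcal C^a}\le \|f\|_{\mathcal C^a},\qquad \|D^k(p_\sigma*f)\|_\infty\le C\sigma^{a-k}\|f\|_{\mathcal C^a},\\ \|p_\sigma*f-f\|_{\mathcal C^{a-q}}\le C\sigma^q\|f\|_{\mathcal C^a},\qquad \|f(\cdot+y)-f\|_{\mathcal C^{a-q}}\le C|y|^q\|f\|_{\mathcal C^a}.\end{gathered}\tag{7}$$

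In this section $b$ is smooth in $x$, and bounded together with all its $x$-derivatives. **Constants depend only on $d$, $H$ and a bound for $\sup_t\|b(t)\|_{\mathcal C^\alpha}$**, and on $p$ where indicated. Put $b_r(y)=b(r,y+B_r)$, and let $\phi_{s,t}$ be the flow of $\dot\theta_r=b_r(\theta_r)$.

Define
$$\nu=\begin{cases}0,&H>\frac12,\\ \frac18,&H=\frac12,\\ \frac12-H,&H<\frac12,\end{cases}\qquad\qquad\kappa=1-H-2\nu .$$
In all three cases $0<\kappa\le\frac12-\nu$. Since $H(\alpha-1)=-\frac12$, for $\delta\le1$ and $\sigma$ comparable to $\delta^H$ we have
$$\|p_\sigma*b\|_\infty\le C\delta^{-\nu},\qquad\|D(p_\sigma*b)\|_\infty\le C\delta^{-1/2},\qquad\|D^2(p_\sigma*b)\|_\infty\le C\delta^{-1/2-H}.\tag{8}$$
For $H>\frac12$ we also have $\|b\|_\infty\le C$.

Given $\mathcal F_s$, the future of $B$ is Gaussian with deterministic covariance. We take conditional expectations of random fields with respect to this law, so that $\mathcal F_s$-measurable arguments may be substituted into them.

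### 3.1 Two preliminary lemmas

The first is a special case of Lê's stochastic sewing lemma [L1].

**Lemma 2.** *Let $\xi$ be adapted and Lipschitz in time, with a deterministic Lipschitz constant. Suppose $|\mathbb E_s(\xi_t-\xi_s)|\le K(t-s)^\mu$ for all $s\le t$, where $\mu>\frac12$. Then for $p\ge2$,*
$$(\mathbb E_s|\xi_t-\xi_s|^p)^{1/p}\le C_{p,\mu}K(t-s)^\mu.$$

*Proof.* Let $R_k=\sum\mathbb E_a(\xi_{a'}-\xi_a)$, summed over the $2^k$ dyadic subintervals $[a,a']$ of $[s,t]$. The difference $R_{k+1}-R_k$ is a sum of $2^k$ martingale differences, each bounded by $2K(2^{-k}(t-s))^\mu$. By Burkholder's inequality its conditional $L^p$ norm is at most $C_pK2^{k(1/2-\mu)}(t-s)^\mu$. Likewise $\xi_t-\xi_s-R_k$ is a sum of $2^k$ martingale differences of size $O(2^{-k})$, so it tends to zero. Sum over $k$. ∎

The second is a form of local nondeterminism with explicit dependence on the number of times. Let
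$$0\le r_0<r_1<\dots<r_n\le t,\qquad t-r_0\le\tau\le1,\qquad r_{n+1}\ge t+\tau,$$
and put $\delta_j=r_j-r_{j-1}$ for $j\le n$. Let $\Sigma$ be the covariance of one coordinate of $(B_{r_1},\dots,B_{r_{n+1}})$ given $\mathcal F_{r_0}$. With $(e_j)$ the standard basis of $\mathbb R^{n+1}$, define
$$v_j=n^{-\nu}\delta_j^H(e_j+\dots+e_n)\quad(j<n),\qquad \sigma_n=\delta_n^H,\qquad\sigma_{n+1}=\tau^H.$$
For $j<n$, set $\sigma_j=(\delta_j\wedge\delta_{j+1})^H$ if $H\le\frac12$, and $\sigma_j=0$ if $H>\frac12$.

**Lemma 3.** *There is $c=c(H)\in(0,1]$ such that*
$$\Sigma\succeq c^2\Big(\sum_{j<n}v_jv_j^T+\sum_{j\le n+1}\sigma_j^2e_je_j^T\Big).$$

*Proof.* Call a function $k$ admissible if $k'\in C_c^\infty(\mathbb R)$ and $k=0$ on $(-\infty,r_0]$. Put $\|k\|_*^2=\int|\widehat{k'}(\xi)|^2|\xi|^{2H-1}d\xi$. For one coordinate of $B$,
$$\operatorname{Var}\Big(\sum_iw_iB_{t_i}\Big)=c_H\int\Big|\sum_iw_i(e^{\mathrm i\xi t_i}-1)\Big|^2|\xi|^{-1-2H}d\xi.$$
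Fourier inversion and Cauchy–Schwarz therefore give $|\sum w_ik(t_i)|^2\le C\|k\|_*^2\operatorname{Var}(\sum w_iB_{t_i})$. Adding times in $[0,r_0]$ does not change the left side. Minimizing over such additions, we get
$$|w\cdot\mathbf k|^2\le C\|k\|_*^2\,w^T\Sigma w,\qquad \mathbf k=(k(r_1),\dots,k(r_{n+1})).$$

Suppose now that admissible functions $k_j$ satisfy
$$\Big\|\sum_ja_jk_j\Big\|_*\le C|a|\quad\text{for all }a.\tag{9}$$
Taking $a_j=w\cdot\mathbf k_j$ shows that $\sum_j\mathbf k_j\mathbf k_j^T\preceq C\Sigma$. So it suffices to realize the vectors $v_j$ and $\sigma_je_j$ by a bounded number of families satisfying (9).

We use one elementary fact. For smooth functions $f_j$ with disjoint compact supports and $0<q\le1$,
$$\Big\|\sum_jf_j\Big\|_{\dot H^q}^2\le2\sum_j\|f_j\|_{\dot H^q}^2.\tag{10}$$
For $q=1$ this is clear. For $q<1$ it follows from the Gagliardo double integral, because at most two of the differences $f_j(x)-f_j(y)$ are nonzero.

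Fix a smooth step function $\chi$ from $0$ to $1$, with $\chi'$ supported inside $(0,1)$. Set $\chi_j(r)=\chi((r-r_{j-1})/\delta_j)$ for $j\le n$, and $\chi_{n+1}(r)=\chi((r-t)/\tau)$. By scaling, $\|\chi_j\|_*=C\delta_j^{-H}$ and $\|\chi_{n+1}\|_*=C\tau^{-H}$.

*The vectors $\sigma_je_j$.* These are realized by $\sigma_j(\chi_j-\chi_{j+1})$ for $j\le n$, and by $\sigma_{n+1}\chi_{n+1}$. All these functions have bounded norm. Treat $j=n$ and $j=n+1$ as one-element families. For $j<n$ and $H\le\frac12$, separate even and odd $j$ and apply (10) with $q=H+\frac12$.

*The vectors $v_j$.* These are realized by $n^{-\nu}\delta_j^H(\chi_j-\chi_{n+1})$. Since $\sum\delta_j\le\tau$, we have $\sum\delta_j^{2H}\le n^{2\nu}\tau^{2H}$. Hence $\|\sum a_j\delta_j^H\chi_{n+1}\|_*\le Cn^\nu|a|$.

It remains to prove the same bound for $k=\sum a_j\delta_j^H\chi_j$. If $H>\frac12$, apply (10) to $k'$ with $q=H-\frac12$. If $H\le\frac12$, use the Sobolev embedding $L^m(\mathbb R)\subset\dot H^{H-1/2}$, where $1/m=1-H$. The functions $\delta_j^H\chi_j'$ have disjoint supports and a fixed $L^m$ norm, so
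$$\|k\|_*\le C\|k'\|_{L^m}\le C\|a\|_{\ell^m}\le Cn^{1/2-H}|a|\le Cn^\nu|a|.\qquad∎$$

In particular, $\operatorname{Var}(B_r\mid\mathcal F_s)$ is comparable to $(r-s)^{2H}$.

### 3.2 Expectations of the flow

**Lemma 4.** *Let $0\le s<t\le1$, $\tau=t-s$ and $y,z\in\mathbb R^d$. Then*
$$\Big|\mathbb E_sD\phi_{s,t}(y)-I-\int_s^t\mathbb E_sDb_r(y)\,dr\Big|\le C\tau^{1/2+\kappa},\tag{11}$$
$$\big|\mathbb E_s\big[(D\phi_{s,t}(y)-I)\otimes Db_{r'}(z)\big]\big|\le C\qquad(t+\tau\le r'\le1),\tag{12}$$
$$\big(\mathbb E_s|\phi_{s,t}(y)-y|^2\big)^{1/2}\le C\tau^{1-\nu}.\tag{13}$$

Iterated expansions combined with Gaussian integration by parts go back to [D] and [BNP]. Here we expand the flow itself, so that each increment of $B$ receives only one derivative.

*Proof.* **Step 1: expansion.** Define
$$\Pi_{r_1}=b_{r_1},\qquad \Pi_{r_1,\dots,r_n}(y)=D\Pi_{r_2,\dots,r_n}(y)\,b_{r_1}(y).$$
Repeated use of the chain rule gives
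$$\phi_{s,t}(y)-y=\sum_{k=1}^{n-1}\int_{\Delta_k(s,t)}\Pi_{\mathbf r}(y)\,d\mathbf r+\int_{\Delta_n(s,t)}\Pi_{\mathbf r}(\phi_{s,r_1}(y))\,d\mathbf r.\tag{14}$$
We test this against $\zeta=g(z+B_{r'})$. Here either $g=1$ and $r'=t+\tau$, or $g$ is an entry of $\tau^{1/2}Db(r',\cdot)$ with $r'$ as in (12).

**Step 2: one term.** We claim that for $s\le r_0<r_1<\dots<r_n\le t$,
$$|\mathbb E_{r_0}[\zeta\,D\Pi_{\mathbf r}(y)]|\le w_n(\mathbf r):=C^nn^{\nu n}\,\delta_n^{-1/2}\prod_{j<n}\delta_j^{-H}(\delta_j\wedge\delta_{j+1})^{-\nu}.\tag{15}$$
Each entry of $\zeta D\Pi_{\mathbf r}(y)$ is a sum of $d^{n-1}$ terms of the form
$$(\mathcal D_1\cdots\mathcal D_nF)(y+B_{r_1},\dots,y+B_{r_n},z+B_{r'}).$$
Here, with superscripts denoting coordinates,
$$F(x)=g(x_{n+1})\prod_{j=1}^nb^{i_{j+1}}(r_j,x_j),\qquad\mathcal D_j=\sum_{l=j}^n\frac{\partial}{\partial x_l^{i_j}}.$$
By Lemma 3 with $r_{n+1}=r'$, the conditional law of the argument is that of
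$$Y+c\sum_{j<n}v_j\otimes\xi_j+c\sum_{j\le n+1}\sigma_je_j\otimes\xi_j',$$
where the $\xi_j,\xi_j'$ are standard Gaussian vectors in $\mathbb R^d$, independent of each other and of $Y$.

Average first over the $\xi_j'$. This convolves the $j$-th factor of $\mathcal D_nF$ with $p_{c\sigma_j}$, and it commutes with $\mathcal D_1,\dots,\mathcal D_{n-1}$. The derivative $\mathcal D_n$ acts on the $n$-th factor only. By (8), the smoothed version of $\mathcal D_nF$ is therefore bounded by
$$C^n\delta_n^{-1/2}\prod_{j<n}(\delta_j\wedge\delta_{j+1})^{-\nu}.$$
For $j<n$, the operator $\mathcal D_j$ acts as $c^{-1}n^\nu\delta_j^{-H}\,\partial/\partial\xi_j^{i_j}$. Integrate by parts once in each of these independent variables, and use $\mathbb E\prod_j|\xi_j^{i_j}|\le1$. This proves (15).

Omitting $\mathcal D_1$ in the same argument gives
$$|\mathbb E_{r_0}\Pi_{\mathbf r}(y)|\le\tau^Hw_n(\mathbf r)\qquad(n\ge2).\tag{16}$$

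**Step 3: integration in time.** Use $(\delta_j\wedge\delta_{j+1})^{-\nu}\le\delta_j^{-\nu}+\delta_{j+1}^{-\nu}$ and expand. We obtain $2^{n-1}$ monomials $\prod_{j\le n}\delta_j^{a_j-1}$, each with
$$\kappa\le a_j\le1,\qquad\sum_{j\le n}a_j=\tfrac12+(n-1)(\kappa+\nu).$$
Formula (5) with $a_{n+1}=1$, together with Stirling's formula, gives
$$\int_{\Delta_n(r_0,t)}w_n\,d\mathbf r\le C^nn^{-\kappa n}\,\tau^{1/2+(n-1)\kappa}.\tag{17}$$

**Step 4: summation.** Multiply (14) by $\zeta$ and apply $\mathbb E_s$. In the remainder, condition first on $\mathcal F_{r_1}$. Both $\phi_{s,r_1}(y)$ and the value of $b_{r_1}$ at this point are $\mathcal F_{r_1}$-measurable, so (15) and (17) apply to $D\Pi_{r_2,\dots,r_n}$. The remainder is thus at most $\|b\|_\infty C^{n-1}(n-1)^{-\kappa(n-1)}$, which tends to zero. Hence
$$\mathbb E_s[\zeta(\phi_{s,t}(y)-y)]=\sum_{n\ge1}\int_{\Delta_n(s,t)}\mathbb E_s[\zeta\,\Pi_{\mathbf r}(y)]\,d\mathbf r.$$
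By (15) and (17), the series of $y$-derivatives converges uniformly. We may therefore differentiate term by term, keeping $z$ fixed. For $\zeta=1$, separating the first term gives (11). The other choice of $\zeta$ gives (12).

Finally, take $\zeta=1$ in the undifferentiated series. By (8), (16) and (17),
$$|\mathbb E_s\phi_{s,t}(y)-y|\le C\tau^{1-\nu}+C\tau^{1/2+H+\kappa}\le C\tau^{1-\nu},$$
because $1-\nu=H+\kappa+\nu$ and $\nu<\frac12$. This holds for all $s,t,y$, so the flow property and Lemma 2 give (13). ∎

### 3.3 Moments of the Jacobian

**Proposition 5.** *Let $N=\lceil\log_2(2+\|Db\|_\infty^2)\rceil$. For every $p\ge2$,*
$$\mathbb E|D\phi_{s,t}(y)|^p\le C_p\,2^{C_pN(t-s)}\qquad(0\le s\le t\le1,\ y\in\mathbb R^d).$$

*Proof.* **Step 1: second moments.** Fix a starting time $s_0$ and $\mathcal F_{s_0}$-measurable $y,v$, with $v$ bounded. Put $\theta_r=\phi_{s_0,r}(y)$ and $u_r=D\phi_{s_0,r}(y)v$. We verify (6), with $S=I$ and time origin $s_0$.

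Let $(J,J')$ be a separated pair with $J=[s,m]$. Define the $\mathcal F_m$-measurable field
$$V(z)=\int_{J'}\mathbb E_mDb_r(z)\,dr.$$
Since $\tau\le r-m\le3\tau$ on $J'$, (8) gives $|V|\le C\tau^{1/2}$ and $|DV|\le C\tau^{1/2-H}$.

For $r\ge m$ we have $u_r=D\phi_{m,r}(\theta_m)u_m$. Applying (11) at both endpoints of $J'$ gives
$$|\mathbb E_mu_{J'}-V(\theta_m)u_m|\le C\tau^{1/2+\kappa}|u_m|.$$
Now freeze at time $s$:
$$V(\theta_m)u_m=V(\theta_s)u_s+V(\theta_m)u_J+(V(\theta_m)-V(\theta_s))u_s.$$
By (13), the last term has $L^2$ norm at most $C\tau^{3/2-H-\nu}\|u_s\|\le C\tau^{1/2+\kappa}\|u_s\|$. Therefore
$$\mathbb E_mu_{J'}=V(\theta_s)u_s+\mathcal R,\qquad\|\mathcal R\|\le C\tau^{1/2}\|u_J\|+C\tau^{1/2+\kappa}U(m).$$

For the main term, $u_J=(D\phi_{s,m}(\theta_s)-I)u_s$ is $\mathcal F_m$-measurable. Conditioning on $\mathcal F_s$ and using (12),
$$|\mathbb E\langle Lu_J,V(\theta_s)u_s\rangle|=\Big|\int_{J'}\mathbb E\langle Lu_J,Db_r(\theta_s)u_s\rangle\,dr\Big|\le C\tau\|u_s\|^2.$$
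With Young's inequality for the term $\|u_J\|\|\mathcal R\|$, this proves (6) for $\varepsilon=\min(\frac12,2\kappa)$.

Apply Lemma 1 with $\Lambda=\|Db\|_\infty U(t)$. By the choice of $N$,
$$\|u_t-v\|^2\le C_0N(t-s_0)U(t)^2\qquad(s_0\le t\le1).$$
If $C_0N(t-s_0)\le\frac14$, it follows that $U(t)\le2\|v\|$. Replacing $v$ by $v\mathbf 1_F$ with $F\in\mathcal F_{s_0}$, we obtain in this range
$$\mathbb E_{s_0}|u_t-v|^2\le4C_0N(t-s_0)|v|^2.\tag{18}$$

**Step 2: higher moments.** We use a John–Nirenberg argument; compare [L2]. Put $\delta=2^{-p-1}/9$ and $\ell=\delta/(4C_0N)$. Assume $t-s_0\le\ell$ and $|v|=1$. By (18) and the flow property,
$$\mathbb E_\sigma|u_t-u_\sigma|^2\le\delta|u_\sigma|^2$$
for every deterministic $\sigma\in[s_0,t]$. This extends to stopping times by approximation from above, since $u$ is bounded and continuous.

Let $\sigma_k$ be the first time at which $|u|=2^k$. Put $\Omega_k=\{\sigma_k\le t\}$ and $\pi_k=\mathbb P(\Omega_k\mid\mathcal F_{s_0})$. Then
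$$2^k\mathbf 1_{\Omega_{k+1}}\le|u_t-u_{\sigma_k}|\mathbf 1_{\Omega_k}+|u_t-u_{\sigma_{k+1}}|\mathbf 1_{\Omega_{k+1}}.$$
Taking conditional $L^2$ norms and using $\pi_{k+1}\le\pi_k$ gives $\pi_{k+1}\le9\delta\pi_k$. Hence
$$\mathbb E_{s_0}|u_t|^p\le\sum_{k\ge0}2^{(k+1)p}(9\delta)^k=2^{p+1}.$$
Divide a general interval $[s,t]$ into at most $1+(t-s)/\ell$ pieces of length at most $\ell$. Successive conditioning and homogeneity in $v$ give the result. ∎

## 4. Proof of Theorem A

Now let $b\in L^\infty\mathcal C^\alpha$, and let $\phi^n$ be the flow of $\dot\theta_r=b^n(r,\theta_r+B_r)$. The first lemma collects standard estimates on the averaged field; compare [CG, GG].

**Lemma 6.** *There is $c\in(0,1)$ such that the following holds almost surely. The fields $\mathcal A^n$ converge to a continuous field $\mathcal A$. For every $R$ there is $K<\infty$ such that, for all $n$, $s\le t$ and $|y|\le R$,*
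$$\begin{gathered}|\mathcal A^n_{s,t}(y)-\mathcal A_{s,t}(y)|\le K2^{-cn},\qquad|\phi^n_{s,t}(y)-y|\le K(t-s)^{1/2},\\ |\phi^n_{s,t}(y)-y-\mathcal A^n_{s,t}(y)|\le K(t-s)^{1+c}.\end{gathered}\tag{19}$$

*Proof.* If $H>\frac12$, then $b$ is bounded and $\alpha$-Hölder, and the claim is immediate with $c=\alpha$. Assume $H\le\frac12$.

For smooth bounded $f$ and $0<q<1$, (7) gives
$$|\mathbb E_sf(r,B_r)|\le C(r-s)^{(\alpha-q)H}\|f(r)\|_{\mathcal C^{\alpha-q}}.$$
Since $1+(\alpha-q)H=\frac12+(1-q)H$, Lemma 2 yields
$$\Big\|\int_s^tf(r,B_r)dr\Big\|_{L^p}\le C_{p,q}\,(t-s)^{1/2+(1-q)H}\sup_r\|f(r)\|_{\mathcal C^{\alpha-q}}.$$

Fix $\eta\in(0,1)$. Put $c=(1-\eta)/16$ and $F^n=\mathcal A^n-\mathcal A^{n-1}$, with $\mathcal A^{-1}=0$. By (7), for $\eta'\in\{\frac18,\frac{1+\eta}2\}$ and every $p$,
$$\|F^n_{s,t}(y)\|_{L^p}\le C2^{-2cn}(t-s)^{1/2+(1-2c)H},$$
$$\|F^n_{s,t}(y)-F^n_{s,t}(y')\|_{L^p}\le C2^{-2cn}|y-y'|^{\eta'}(t-s)^{1/2+(1-2c-\eta')H}.$$

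Apply Kolmogorov's criterion in $y$ and in time on each cube $z+[-2,2]^d$, $z\in\mathbb Z^d$. With an arbitrarily small loss in the exponents, the resulting Hölder constants have $L^p$ norm at most $C2^{-2cn}$, uniformly in $z$. For large $p$, their $p$-th powers are therefore almost surely summable over $n$ and $z$ with weights $2^{cnp}(1+|z|)^{-p(1-\eta)/2}$.

Put $\mu=\frac{1+H}2$. We conclude that for some almost surely finite $K$, all $R\ge1$ and all $|y|,|y'|\le R$,
$$\frac{|F^n_{s,t}(y)|}{(t-s)^\mu}+\frac{|F^n_{s,t}(y)-F^n_{s,t}(y')|}{(t-s)^{1/2}|y-y'|^\eta}\le K2^{-cn}R^{(1-\eta)/2}.\tag{20}$$
Summing over $n$ gives the first bound in (19). It also gives (20), without the factor $2^{-cn}$, for $\mathcal A^n$ and $\mathcal A$.

Choose $\eta$ with $\eta\mu>\frac12$. We use the deterministic sewing lemma [FH, Lemma 4.2]: if $|\Xi_{s,t}-\Xi_{s,m}-\Xi_{m,t}|\le K(t-s)^{1+\varepsilon}$, then the Riemann sums of $\Xi$ over $[s,t]$ converge to a limit within $C_\varepsilon K(t-s)^{1+\varepsilon}$ of $\Xi_{s,t}$.

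Let $\theta=\phi^n_{s,\cdot}(y)$, and let $\Theta<\infty$ be its $\mu$-Hölder seminorm. The path stays in the ball of radius $R+\Theta$. Sewing $\Xi_{r,t}=\mathcal A^n_{r,t}(\theta_r)$ gives
$$|\theta_t-\theta_r-\mathcal A^n_{r,t}(\theta_r)|\le CK(R+\Theta)^{(1-\eta)/2}\,\Theta^\eta\,(t-r)^{1/2+\eta\mu}.$$
Hence $\Theta\le CK(R+\Theta)^{(1-\eta)/2}(1+\Theta^\eta)$. The right side grows sublinearly in $\Theta$, so $\Theta$ is bounded independently of $n$, $s$ and $y$. After decreasing $c$, the remaining bounds in (19) follow. ∎

**Remark.** Let $H\le\frac12$. Estimate (20) holds for every $\eta<1$. By the sewing lemma, (2) is therefore equivalent to the following: $\theta$ is Hölder of some order greater than $\frac12$, and its increments are the limits of the Riemann sums of $\mathcal A_{s,t}(\theta_s)$. The sewing estimate is uniform in $n$. So (2) also holds for any path of this regularity for which $\int_0^\cdot b^n(r,X_r)dr\to\theta-x$ along a subsequence.

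**Lemma 7.** *For each $\rho\in(0,\frac12)$ there is a deterministic $T_\rho>0$ such that, almost surely, for every $R$ there is $K<\infty$ with*
$$|\phi^n_{s,t}(y)-\phi^n_{s,t}(y')|\le K2^{\rho n}|y-y'|^{1-\rho}$$
*for all $n\ge1$, all $|y|,|y'|\le R$, and all $s,t\in2^{-n}\mathbb Z\cap[0,1]$ with $0\le t-s\le T_\rho$.*

*Proof.* The drifts $b^n$ are uniformly bounded in $L^\infty\mathcal C^\alpha$, and $\|Db^n\|_\infty\le C2^{(1-\alpha)n}$. So Proposition 5 applies with $N\le Cn$.

Take $p=(d+4)/\rho$, and choose $T_\rho$ so small that $\mathbb E|D\phi^n_{s,t}(y)|^p\le C_p2^n$ whenever $t-s\le T_\rho$. There are at most $(2^n+1)^2$ relevant pairs $(s,t)$, so
$$\mathbb E\sum_n2^{-4n}\sum_{s,t}\int_{|y|\le R}|D\phi^n_{s,t}(y)|^pdy<\infty.$$
Morrey's inequality then bounds the $(1-d/p)$-Hölder seminorm of $\phi^n_{s,t}$ on the ball by $K2^{4n/p}$. Since $d/p\le\rho$ and $4/p\le\rho$, the claim follows. ∎

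Fix a path of $B$ for which Lemma 6 holds and Lemma 7 holds for all rational $\rho$. This event does not depend on $x$.

**Existence.** By (19), the paths $\phi^n_{0,\cdot}(x)$ are uniformly bounded. By (19) on a larger ball and the flow property, they are equicontinuous, and every limit point satisfies (2).

**Uniqueness.** We use the flow comparison of Shaposhnikov [S], applied to the approximate flows. Let $\theta$ and $\tilde\theta$ satisfy (2), with a common exponent $\varepsilon\le c$. Choose a rational $\rho$ so small that
$$\lambda:=(1+\varepsilon)(1-\rho)-1-2\rho/c>0.$$
Let $s<t$ be dyadic with $t-s\le T_\rho$. For large $k$, partition $[s,t]$ by points $t_i$ with mesh $h=2^{-k}$. Put $n=\lceil2k/c\rceil$, so that $n\ge k$ and $2^{-cn}\le h^2$. By (2) and (19),
$$|\theta_{t_{i+1}}-\phi^n_{t_i,t_{i+1}}(\theta_{t_i})|\le Kh^{1+\varepsilon}.$$
All these points lie in a fixed ball. Telescoping and Lemma 7 give
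$$\begin{aligned}|\theta_t-\phi^n_{s,t}(\theta_s)|&\le\sum_i\big|\phi^n_{t_{i+1},t}(\theta_{t_{i+1}})-\phi^n_{t_{i+1},t}\big(\phi^n_{t_i,t_{i+1}}(\theta_{t_i})\big)\big|\\&\le Kh^{-1}2^{\rho n}h^{(1+\varepsilon)(1-\rho)}\le Kh^\lambda.\end{aligned}$$
The same bound holds for $\tilde\theta$. Letting $k\to\infty$, we see that $\theta_s=\tilde\theta_s$ implies $\theta_t=\tilde\theta_t$. By iteration and continuity, solutions with the same initial value coincide.

In particular, the sequence $\phi^n_{0,\cdot}(x)$ has only one limit point, so it converges. This proves Theorem A. ∎

## 5. Proof of Theorem B

Constants now depend only on $\sup_{t\le1}\|S(t)\|_{\rm op}$, on $K$ and $\beta$ in (4), and on the assumed bounds for $b$.

### Step 1: Gaussian estimates

Let $P_tf(x)=\mathbb Ef(S(t)x+Z_t)$, for bounded Borel $f$ with values in $\mathbb R$ or $E$. The Cameron–Martin formula [DZ, Chapter 9] gives
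$$DP_tf(x)h=\mathbb E[f(S(t)x+Z_t)\,\xi_{t,h}],$$
where $\xi_{t,h}$ is centred Gaussian with variance $|Q_t^{-1/2}S(t)h|^2$. Thus
$$\operatorname{Lip}(P_tf)\le Ct^{-\beta}\|f\|_\infty.\tag{21}$$

Call $f$ *of drift type* if $f=Lb(r,\cdot)$ for some $r$ and some operator $L$ with $\|L\|_{\rm op}\le C$. For every $\tau\in(0,1]$, such a function can be split as
$$f=f^1+f^2,\qquad\|f^1\|_\infty\le C\tau^{\beta-1/2},\qquad\operatorname{Lip}(f^2)\le C\tau^{-1/2}.\tag{22}$$
If $\beta=\frac12$, take $f^2=0$. Otherwise restrict $f$ to a maximal $\tau^\beta$-separated subset of $E$. The Hölder condition makes the restriction Lipschitz with constant $C\tau^{-1/2}$. By Kirszbraun's theorem it has an extension $f^2:E\to E$ with the same constant. Every point lies within $\tau^\beta$ of the subset, which gives the bound on $f^1$. (A scalar splitting of this kind is used in [ABGS].)

Write $\nabla_hf=f(\cdot+h)-f$, and note that $\nabla_hP_tf=P_{t/2}\nabla_{S(t/2)h}P_{t/2}f$. For $f$ of drift type, (21) and (22) therefore give
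$$\operatorname{Lip}(P_tf)\le Ct^{-1/2},\qquad\operatorname{Lip}(\nabla_hP_tf)\le Ct^{-1/2-\beta}|h|.\tag{23}$$

### Step 2: conditional expectations of any solution

Let $X$ be a solution on any filtered probability space. Put $\mathcal B_rg(x)=Dg(x)b(r,x)$. For bounded Borel $f$ we claim that
$$\mathbb E_sf(X_t)=P_{t-s}f(X_s)+\int_s^t\mathbb E_s\big[(\mathcal B_rP_{t-r}f)(X_r)\big]dr.\tag{24}$$
Indeed, the process
$$r\mapsto S(t-r)X_r+\int_r^tS(t-v)G\,dW_v$$
has an absolutely continuous version with derivative $S(t-r)b(r,X_r)$. For $f\in C_b^1$, the chain rule and conditioning on $\mathcal F_r$ give (24). By the Cameron–Martin formula and $\beta<1$, identity (24) is preserved under bounded pointwise limits of $f$. The monotone class theorem extends it to all bounded Borel $f$.

Now iterate (24). The remainders tend to zero by (21) and (5). So $\mathbb E_sf(X_t)=T_{s,t}f(X_s)$, where
$$T_{s,t}f=P_{t-s}f+\sum_{n\ge1}\int_{\Delta_n(s,t)}P_{r_1-s}\mathcal B_{r_1}P_{r_2-r_1}\cdots\mathcal B_{r_n}P_{t-r_n}f\,d\mathbf r.$$
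This operator does not depend on the solution.

With $r_0=s$, the $n$-th integrand has Lipschitz constant at most
$$C^n\prod_{j\le n}(r_j-r_{j-1})^{-\beta}\operatorname{Lip}(P_{t-r_n}f).$$
Its supremum norm obeys the same bound without the factor $j=1$. Summing with (5), we get
$$\|T_{s,t}f\|_\infty\le C\|f\|_\infty,\qquad\operatorname{Lip}(T_{s,t}f)\le C(t-s)^{-\beta}\|f\|_\infty.\tag{25}$$
For $f$ of drift type, using (23) in the last factor gives
$$\operatorname{Lip}(T_{s,t}f-P_{t-s}f)\le C(t-s)^{1/2-\beta}.\tag{26}$$

### Step 3: the correlation estimate

Let $X$ and $Y$ be solutions with the same filtration, noise and initial value; the initial value may be random. Put $u=Y-X$. For $J=[s,m]$,
$$u_J=\int_JS(m-r)\big(b(r,Y_r)-b(r,X_r)\big)dr,\qquad|u_J|\le C|J|.$$
We verify (6). Let $(J,J')$ be a separated pair, and let $m'$ be the right endpoint of $J'$. Define
$$V=\int_{J'}P_{r-m}\big[S(m'-r)b(r,\cdot)\big]dr,\qquad\Psi_h=\nabla_hV.$$
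By (23),
$$\operatorname{Lip}V\le C\tau^{1/2},\qquad\|\Psi_h\|_\infty\le C\tau^{1/2}|h|,\qquad\operatorname{Lip}\Psi_h\le C\tau^{1/2-\beta}|h|.$$

Freeze the difference at time $s$ by taking $h=S(\tau)u_s$, so that $Y_m=X_m+h+u_J$. By (26),
$$\mathbb E_mu_{J'}=\Psi_h(X_m)+\mathcal R,\qquad|\mathcal R|\le C\tau^{1/2}|u_J|+C\tau^{3/2-\beta}|u_m|.$$
By Young's inequality, the contribution of $\mathcal R$ satisfies (6) with $\varepsilon=\min(\frac12,2-2\beta)$. It remains to prove
$$|\mathbb E\langle Lu_J,\Psi_h(X_m)\rangle|\le C\tau U(m)^2.\tag{27}$$

Fix $r\in(s,m)$, and split $f=LS(m-r)b(r,\cdot)$ as in (22). Then
$$\begin{aligned}\langle f(Y_r)-f(X_r),\Psi_h(X_m)\rangle={}&\langle f^2(Y_r)-f^2(X_r),\Psi_h(X_m)\rangle\\&+\langle f^1(Y_r),\Psi_h(X_m)-\Psi_h(Y_m)\rangle\\&+\big[\langle f^1(Y_r),\Psi_h(Y_m)\rangle-\langle f^1(X_r),\Psi_h(X_m)\rangle\big].\end{aligned}$$
The first term is bounded by $C|u_r||h|$, and the second by $C|u_m||h|$.

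Each term in the bracket involves only one solution. For deterministic $h$, Step 2 shows that the conditional expectation of the bracket given $\mathcal F_s$ is
$$F_h(Y_s)-F_h(X_s),\qquad F_h=T_{s,r}\langle f^1,T_{r,m}\Psi_h\rangle.$$
By (25), this is at most $C(r-s)^{-\beta}\tau^\beta|h||u_s|$ in absolute value. The bracket is Lipschitz in $h$, so the bound extends by approximation to our $\mathcal F_s$-measurable $h$. Thus
$$|\mathbb E\langle f(Y_r)-f(X_r),\Psi_h(X_m)\rangle|\le C\big(1+\tau^\beta(r-s)^{-\beta}\big)U(m)^2.$$
The left side does not involve the splitting, so no measurable choice of $f^1,f^2$ in $r$ is needed. Integrating over $r\in J$ proves (27).

### Step 4: uniqueness

Lemma 1 gives
$$U(t)^2\le C2^{-N}+CN\int_0^tU(r)^2dr\qquad\text{for every }N\ge1.$$
By Gronwall's inequality, $U(t)^2\le C2^{-N}e^{CNt}$. Letting $N\to\infty$ gives $U(t)=0$ for $t<(\ln2)/C$. Restarting finitely many times and using the continuity of $u$, we get $X=Y$ on $[0,1]$.

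### Step 5: existence

Suppose $\beta=\frac12$. Then (4) implies
$$|S(t)^*y|^2\le K^2t^{-1}\int_0^t|G^*S(r)^*y|^2dr.$$
Letting $t\to0$ gives $|y|\le K|G^*y|$. So $G$ has a bounded right inverse, and Girsanov's theorem provides a weak solution.

Suppose $\beta>\frac12$. Then $b$ is continuous in $x$, and (4) makes $S(t)$ compact for $t>0$. The map $g\mapsto\int_0^\cdot S(\cdot-r)g(r)dr$ is therefore compact from $L^\infty(0,1;E)$ to $C([0,1];E)$ [DZ, Chapter 8]. Hence the adapted approximations
$$\theta^n_t=\int_0^tS(t-r)\,b\big(r,S(r)x+\theta^n_{(r-1/n)^+}+Z_r\big)dr$$
are tight. Regard $Z$ as an element of $L^2(0,1;E)$. By continuity and boundedness of $b$, any limit in law of $(\theta^n,Z,W)$ gives a weak solution.

Finally, apply the Yamada–Watanabe theorem, in the general form of [K], to the continuous process $X-Z$. It states that weak existence and pathwise uniqueness make every solution the same non-anticipating measurable function of $W$. This proves Theorem B. ∎

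The restriction on initial conditions in [DFPR2] can be removed as well.

**Corollary.** *Let $G=I$, let $Z$ have continuous paths in $E$, and let $b$ be Borel and bounded on bounded sets. Then pathwise uniqueness holds for (3) for every $x\in E$.*

*Proof.* Let $X$ be a solution, and let $\sigma$ be its exit time from the ball of radius $R>|x|$. Let $\Phi^R$ be the solution map for the bounded drift $b^R=b\mathbf 1_{\{|\cdot|\le R\}}$.

Define $\tilde X$ by switching off the drift of $X$ after time $\sigma$. Then $\tilde X$ solves the equation with drift $b^R$ and noise
$$\tilde W=W-\int_0^\cdot\mathbf 1_{\{r\ge\sigma\}}b^R(r,\tilde X_r)\,dr,$$
which is a cylindrical Wiener process under an equivalent measure. So $\tilde X=\Phi^R(\tilde W)$. Since $\tilde W=W$ up to time $\sigma$, we have $X=\Phi^R(W)$ up to time $\sigma$. Any two solutions therefore agree until one of them leaves the ball. Let $R\to\infty$. ∎
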